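# Actions of nonamenable groups on classifiable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable nonamenable group has a continuum of strongly outer actions, pairwise not cocycle conjugate, on every unital separable simple nuclear $\mathcal Z$-stable C\*-algebra, and that cocycle conjugacy is complete analytic. This confirms the nonamenable half of a conjecture of Gardella and Lupini. On a unital Kirchberg algebra, we show that cocycle conjugacy is a complete orbit equivalence relation. The proofs use spectral gap to recover the fixed point algebra of a shift action.

## 1. Introduction

The classification of group actions on the hyperfinite II$_1$ factor $R$ is governed by amenability. An amenable group has one outer action up to cocycle conjugacy [Oc85]. A nonamenable group has at least two [Jo83], and in fact uncountably many [BV15].

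Gardella and Lupini [GL18] conjectured the same dichotomy for strongly outer actions of a torsion-free countable group $G$ on a strongly self-absorbing C\*-algebra:

1. If $G$ is amenable, there is one such action up to cocycle conjugacy.
2. If $G$ is nonamenable, there are uncountably many, and cocycle conjugacy is complete analytic.

For Kirchberg algebras, (1) is a theorem of Gabe and Szabó [GS24]. Statement (2) was proved in [GL18] for UHF algebras and groups having an infinite subgroup with the relative property (T). In [GL21], uncountably many actions were constructed on tracial $\mathcal Z$-stable algebras when $G$ contains $\mathbb F_2$. To our knowledge, the general case has remained open. We prove (2) for all nonamenable groups and a much larger class of algebras.

**Theorem A.** *Let $G$ be a countable nonamenable group and $A$ a unital separable simple nuclear $\mathcal Z$-stable C\*-algebra, for instance a strongly self-absorbing one. Isomorphism of countable graphs is Borel reducible to cocycle conjugacy of strongly outer actions of $G$ on $A$. In particular, there is a continuum of cocycle conjugacy classes of such actions, and the relation is complete analytic.*

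This follows from two sharper results. In the presence of a trace, neither simplicity nor nuclearity is needed.

**Theorem B.** *Let $G$ be a countable nonamenable group and $A$ a unital separable $\mathcal Z$-stable C\*-algebra with a tracial state. There is a Borel map assigning to each countable torsion-free abelian group $H$ a strongly outer action $\alpha^H$ of $G$ on $A$, such that:*

- *if $H\cong H'$, then $\alpha^H$ and $\alpha^{H'}$ are conjugate;*
- *if $\alpha^H$ and $\alpha^{H'}$ are cocycle conjugate, then $H\cong H'$.*

In the purely infinite case we obtain the exact complexity.

**Theorem C.** *Let $G$ be a countable nonamenable group and $A$ a unital Kirchberg algebra. Cocycle conjugacy of outer actions of $G$ on $A$ is Borel bireducible with the complete orbit equivalence relation of Polish group actions.*

The proofs follow the strategy by which Verraedt [Ve15] recovers the state from a type III Bernoulli crossed product. There, the copy of $L\mathbb R$ in the continuous core is fixed by the shift, and Popa's spectral gap principle [Po08] forces every cocycle conjugacy to respect it. The same mechanism, with a discrete amenable group $\Lambda$ in place of $\mathbb R$, appears earlier in work of Brothier and Vaes [BV15].

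Two obstacles arise for C\*-algebras. First, the crossed product by $\Lambda$ changes the K-theory, and so changes the algebra being acted on. We remove this obstacle by taking $\Lambda$ acyclic and storing the invariant in its center. The von Neumann algebraic input, Theorem 4.1, is essentially that of [BV15]. We prove it because we need an arbitrary coefficient factor.

Second, a Kirchberg algebra has no preferred weak closure. Here we replace the tensor shift by a shift on Fock space. Nonamenability forces every invariant irreducible representation to have a vacuum, and spectral gap recovers the spectrum of the algebra of fixed coefficients, including its topology.

We do not determine the exact complexity in the tracial case, and we do not address (1).

## 2. Preliminaries

Throughout, $G$ is a countable nonamenable group. Tensor products of C\*-algebras are minimal.

### 2.1. Cocycle conjugacy and Borel reducibility

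Two actions $\alpha,\beta$ on unital algebras are *cocycle conjugate* if there are an isomorphism $\psi$ and unitaries $V_g$ with
$$\psi\alpha_g\psi^{-1}=\operatorname{Ad}V_g\circ\beta_g,\qquad V_{gh}=V_g\beta_g(V_h).$$
An action on $A$ is *strongly outer* if, for $g\ne e$, the automorphism $\alpha_g$ is outer and remains outer on $\pi_\tau(A)''$ for every $\alpha_g$-invariant tracial state $\tau$. For separable $A$, the actions form a Polish space $\operatorname{Act}(G,A)\subset\operatorname{Aut}(A)^G$, on which cocycle conjugacy is analytic.

We use three results on Borel reducibility.

- Isomorphism of countable graphs is complete analytic [FS89].
- It is Borel reducible to isomorphism of countable torsion-free abelian groups [PS24].
- Every orbit equivalence relation of a Polish group is Borel reducible to homeomorphism of compact subsets of the Hilbert cube [Zi16].

**Lemma 2.1.** *Fix an action $G\curvearrowright\mathbb N$ and a standard Borel space $X$. For $x\in X$, let $\beta^x$ be an action on a C\*-algebra $B_x\cong A$ with generators $b_n(x)$ satisfying $\beta^x_g(b_n(x))=b_{g\cdot n}(x)$. Assume that $x\mapsto\|p(b_1(x),b_2(x),\dots)\|$ is Borel for every rational $*$-polynomial $p$. Then there is a Borel map $x\mapsto\alpha^x\in\operatorname{Act}(G,A)$ with $\alpha^x$ conjugate to $\beta^x$.*

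*Proof.* Consider the pairs $(x,(a_n))\in X\times A^{\mathbb N}$ such that the $a_n$ generate $A$ and $\|p(a)\|=\|p(b(x))\|$ for all $p$. They form a Borel set. The orbits of $\operatorname{Aut}(A)$ on this set are exactly the fibers over $X$. A smooth orbit equivalence relation of a Polish group has a Borel transversal [Bu79], so we can choose $a_n(x)$ in a Borel way. Put $\alpha^x_g(a_n(x))=a_{g\cdot n}(x)$. ∎

**Lemma 2.2.** *For unital separable $A$, cocycle conjugacy on $\operatorname{Act}(G,A)$ is Borel reducible to an orbit equivalence relation of a Polish group.*

*Proof.* Put $\tilde\alpha=\operatorname{Ad}\lambda\otimes\alpha$ on $\mathcal K(\ell^2G)\otimes A$, and $p=e_{ee}\otimes1$. We show that $\alpha,\beta$ are cocycle conjugate if and only if $\tilde\alpha,\tilde\beta$ are conjugate under the closed group of automorphisms fixing $p$.

If $\beta_g=\operatorname{Ad}V_g\circ\alpha_g$ for a cocycle $V$, the multiplier $\sum_he_{hh}\otimes V_h$ conjugates $\tilde\alpha$ to $\tilde\beta$ and commutes with $p$.

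Conversely, let $\Psi$ be a conjugacy fixing $p$. It is a cocycle conjugacy from $\mathrm{id}\otimes\alpha$ to $\mathrm{id}\otimes\beta$, with cocycle $\Psi(\lambda_g^*\otimes1)(\lambda_g\otimes1)$. Both actions fix $p$, so the cocycle commutes with $p$. Restrict to the corner. ∎

### 2.2. Intertwining by bimodules

Let $P,Q$ be von Neumann subalgebras of a separable II$_1$ factor $N$. By [Po06], the following conditions are equivalent. We write $P\prec_NQ$ when they hold.

- There are a projection $p\in M_k(Q)$, a normal unital homomorphism $\theta:P\to pM_k(Q)p$ and a nonzero partial isometry $v\in M_{1,k}(N)p$ with $xv=v\theta(x)$ for $x\in P$.
- $L^2(N)$ has a nonzero $P$-$Q$-subbimodule of finite right dimension.
- No sequence $x_n\in\mathcal U(P)$ satisfies $\|E_Q(ax_nb)\|_2\to0$ for all $a,b\in N$.

One can arrange that $E_{M_k(Q)}(v^*v)$ has support $p$. Moreover, $P\prec_NQ$ implies $Q'\cap N\prec_NP'\cap N$ [Va08, Lemma 3.5].

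### 2.3. Acyclic groups with a given center

A group $\Lambda$ is *pseudo-mitotic*, or *binate*, if for each finitely generated subgroup $L$ there are a homomorphism $\psi:L\to\Lambda$, whose range commutes with $L$, and an element $t\in\Lambda$ such that
$$g\psi(g)=t^{-1}\psi(g)t\qquad(g\in L).$$
Such groups are acyclic, meaning that $H_n(\Lambda,\mathbb Z)=0$ for $n\ge1$ [Var85, Be89].

Acyclic groups with a prescribed center go back to [BDH80]. We need amenable torsion-free ones.

**Lemma 2.3.** *There is a Borel construction, respecting isomorphisms, that assigns to each countable torsion-free abelian group $H$ a countably infinite, torsion-free, amenable, acyclic group $\Lambda_H$ with center $H$.*

*Proof.* We construct solvable groups $H=\Lambda_0\subset\Lambda_1\subset\cdots$ such that $H$ is central in $\Lambda_n$ and $\Lambda_n/H$ is torsion-free.

Let $F$ be the group of maps $f:\mathbb Z\to\Lambda_n$ that equal $e$ near $-\infty$ and are constant near $+\infty$. Let $F_0$ consist of the finitely supported maps $\mathbb Z\to H$ whose values have product $e$. This subgroup is central and shift invariant. Put
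$$\Lambda_{n+1}=(F/F_0)\rtimes\langle t\rangle,\qquad (tft^{-1})(k)=f(k-1),$$
and embed $\Lambda_n$ at the coordinate $0$.

The group $\Lambda_{n+1}$ is countable and solvable, and $H$ is central in it. The quotient by $H$ is $(F/H^{(\mathbb Z)})\rtimes\mathbb Z$. If $f^m\in H^{(\mathbb Z)}$ with $m\ge1$, then $f$ takes values in $H$, because $\Lambda_n/H$ is torsion-free. It also has finite support, because $H$ is torsion-free. So $\Lambda_{n+1}/H$ is torsion-free.

Let $\Lambda_H=\bigcup_n\Lambda_n$. It is torsion-free and amenable. An element of $\Lambda_n\setminus H$ does not commute with $t\in\Lambda_{n+1}$, so the center is $H$.

For $g\in\Lambda_n$, let $\psi(g)\in F$ equal $g$ on $[1,\infty)$ and $e$ elsewhere. The range of $\psi$ commutes with $\Lambda_n$, and $g\psi(g)=t^{-1}\psi(g)t$. Hence $\Lambda_H$ is acyclic.

Every step is natural in $H$ and effective in its multiplication table. ∎

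### 2.4. Structural properties of tensor shifts

Let $\Lambda$ be a countably infinite torsion-free group, with an outer action on a separable II$_1$ factor $Q$. Let $\Lambda$ act on $B=R^\Lambda$ by the Bernoulli shift. Write $\sigma$ for the diagonal action on $Q\mathbin{\overline\otimes}B^G$. For $F\subset G$, put
$$N(F)=(Q\mathbin{\overline\otimes}B^F)\rtimes\Lambda,\qquad N=N(G),\qquad D=N(\emptyset),\qquad C=Q\mathbin{\overline\otimes}B^G .$$
The shift on $B^G$ extends to an action $\alpha$ of $G$ on $N$ that fixes $D$ pointwise.

**Lemma 2.4.**

1. *$Q'\cap N=B^G$, the subfactors $C$ and $D$ are irreducible, and $\alpha$ is outer.*
2. *Let $x_n\in D$ be bounded, with $\|E_Q(x_nu_\lambda^*)\|_2\to0$ for every $\lambda\in\Lambda$. Then $\|E_D(ax_nb)\|_2\to0$ for all $a,b\in N\ominus D$.*

*Proof.* Outerness on $Q$ gives $Q'\cap N=B^G$. This is a factor on which $\Lambda$ acts ergodically, which proves irreducibility. A unitary implementing $\alpha_g$ would commute with $D$ and so be scalar, forcing $g=e$.

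For (2), by density and $D$-bimodularity we may take $a,b\in B^G$ of trace zero. Then
$$E_D(ax_nb)=\sum_\lambda\tau(a\sigma_\lambda(b))\,E_Q(x_nu_\lambda^*)u_\lambda ,$$
and $\tau(a\sigma_\lambda(b))\to0$ as $\lambda\to\infty$. ∎

For the C\*-algebraic model, put
$$J=(\{*\}\sqcup G)\times\Lambda,\qquad E_\Lambda=\mathcal Z^{\otimes J}\rtimes\Lambda .$$
The group $\Lambda$ translates the second coordinate. The group $G$ translates the first and fixes $*$. This defines an action $\beta^\Lambda$ of $G$ on $E_\Lambda$.

**Lemma 2.5.** *If $\Lambda$ is infinite, torsion-free, amenable and acyclic, then $E_\Lambda$ has a unique tracial state and $E_\Lambda\otimes\mathcal Z\cong\mathcal Z$.*

*Proof.* The algebra $\mathcal Z^{\otimes J}\cong\mathcal Z$ has a unique trace, and $\Lambda$ acts outerly on its weak closure $R^J$. Hence $E_\Lambda$ is simple [Ki81]. It is nuclear because $\Lambda$ is amenable.

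In the GNS representation of any tracial state of $E_\Lambda$, the expectation of $u_\lambda$ onto $R^J$ intertwines $\sigma_\lambda$ with the identity. It therefore vanishes for $\lambda\ne e$, so the trace is unique.

The inclusion $\mathbb C\to\mathcal Z^{\otimes J}$ is equivariant and is a KK-equivalence. For torsion-free amenable groups, every such homomorphism is a $KK^\Lambda$-equivalence [HK01, MN06]. Thus $C^*(\Lambda)\to E_\Lambda$ is a KK-equivalence.

The algebra $C^*(\Lambda)$ satisfies the UCT [Tu99], and the assembly map $K_*(B\Lambda)\to K_*(C^*(\Lambda))$ is an isomorphism [HK01]. Since $\Lambda$ is acyclic, $B\Lambda$ has the K-homology of a point. So $E_\Lambda$ satisfies the UCT and
$$(K_0(E_\Lambda),[1],K_1(E_\Lambda))\cong(\mathbb Z,1,0).$$
Unital separable simple nuclear $\mathcal Z$-stable UCT algebras are classified by K-theory and traces (see [CGSTW23]). Hence $E_\Lambda\otimes\mathcal Z\cong\mathcal Z$. ∎

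### 2.5. Structural properties of Fock shifts

Let $Y$ be a compact metrizable space and $\rho$ a faithful unital representation of $C(Y)$ on a separable Hilbert space $\mathcal H_0$. Put $\mathcal H=\ell^2(G)\otimes\mathcal H_0$.

Let $\mathcal T_Y$ be the universal C\*-algebra generated by a unital copy of $C(Y)$ and elements $s(\xi)$, linear in $\xi\in\mathcal H$, subject to
$$s(\eta)^*s(\xi)=\langle\xi,\eta\rangle1,\qquad c\,s(\xi)=s((1\otimes\rho(c))\xi).$$
This is the Toeplitz–Pimsner algebra of the correspondence $\mathcal H\otimes C(Y)$. Define an action of $G$ by
$$\gamma_g(c)=c,\qquad\gamma_g(s(\xi))=s((\lambda_g\otimes1)\xi).$$
Constructions of this kind are used to produce actions on Kirchberg algebras in [Me21, OS21].

The representation $1\otimes\rho$ is faithful and contains no nonzero compact operators. By [Ku04, Pi97], $\mathcal T_Y$ is therefore a Kirchberg algebra, and $C(Y)\to\mathcal T_Y$ is a KK-equivalence. If $Y$ is contractible, the Kirchberg–Phillips theorem gives $\mathcal T_Y\cong\mathcal O_\infty$ [Ph00].

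**Lemma 2.6.** *For every unital C\*-algebra $A$, the action $\mathrm{id}\otimes\gamma$ on $A\otimes\mathcal T_Y$ is outer.*

*Proof.* Fix $g\ne e$ and a unit vector $\eta\in\mathcal H_0$, and put $s_h=1\otimes s(\delta_h\otimes\eta)$. We claim that $\|s_{gh}^*bs_h\|\to0$ as $h\to\infty$, for every $b\in A\otimes\mathcal T_Y$.

It suffices to take
$$b=a\otimes s(\xi_1)\cdots s(\xi_m)\,c\,s(\eta_n)^*\cdots s(\eta_1)^*,$$
with all vectors finitely supported in $G$. If $m+n>0$, the product $s_{gh}^*bs_h$ vanishes for large $h$. If $m=n=0$, it vanishes because $gh\ne h$.

A unitary $v$ implementing $\mathrm{id}\otimes\gamma_g$ would satisfy $s_{gh}^*vs_h=v$ for all $h$, contradicting the claim. ∎

A unital representation $\varrho$ of $A\otimes C(Y)$ on $\mathcal W$ induces a *Fock representation* $\pi_\varrho$ of $A\otimes\mathcal T_Y$ on
$$\bigoplus_{n\ge0}\mathcal H^{\otimes n}\otimes\mathcal W .$$
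The elements $s(\xi)$ act by creation, and $A$ acts on $\mathcal W$. The algebra $C(Y)$ acts on the first tensor factor, which is $\mathcal W$ itself when $n=0$. The action is implemented by
$$U^\varrho_g=\bigoplus_{n\ge0}(\lambda_g\otimes1)^{\otimes n}\otimes1 .$$
The *vacuum space* $\mathcal W$ is cyclic and is the joint kernel of the $s(\xi)^*$. Consequently, $\pi_\varrho$ is irreducible exactly when $\varrho$ is, and it determines $\varrho$ up to equivalence.

## 3. Two technical lemmas

The first lemma locates fixed point algebras of perturbed tensor shifts, in the setting of Section 2.4. It is the analogue of [Ve15, Lemma 3.1] and [BV15, Lemma 3.3]. In place of a malleable deformation, we use a map on finite sets from Ozawa's work on wreath products (see [BO08, Section 15.3]).

**Lemma 3.1.** *Let $P\subset N$ be a von Neumann subalgebra. Suppose that there are unitaries $V_g\in N$ with $V_g\alpha_g(x)V_g^*=x$ for all $x\in P$ and $g\in G$. Then $P\prec_ND$.*

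*Proof.* Fix a proper length function on $G$, with balls $G_k$.

**Step 1.** We prove that
$$\sup_{x\in\mathcal U(P)}\|x-E_{N(G_k)}(x)\|_2\longrightarrow0 .\tag{3.1}$$

For finite $F\subset G$, let $p_F$ be the projection of $L^2(N)$ onto the closed span of $(B\ominus\mathbb C)^FD$. These projections are orthogonal and sum to $1$.

For $F\ne\emptyset$, put
$$\nu_F=\sum_{h\in F}(|h|+\#F)\delta_h,\qquad\mu_F=\nu_F/\|\nu_F\|_1 .$$
For fixed $g\in G$ and finite $F_0\subset G$, both $\|\nu_{gF}-g\nu_F\|_1$ and $\|\nu_{F\cup F_0}-\nu_F\|_1$ are $O(\#F)$. On the other hand, $\|\nu_F\|_1\ge k+(\#F)^2$ when $F\not\subset G_k$. Therefore
$$\sup_{F\not\subset G_k}\big(\|\mu_{gF}-g\mu_F\|_1+\|\mu_{F\cup F_0}-\mu_F\|_1\big)\longrightarrow0 .\tag{3.2}$$

Fix a free ultrafilter $\omega$. For a sequence $x=(x_n)$ of unitaries in $N$, define a positive functional on $\ell^\infty(G)$ by
$$m_x(f)=\lim_{k\to\infty}\lim_{n\to\omega}\sum_{F\not\subset G_k}\mu_F(f)\,\|p_Fx_n\|_2^2 .$$
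The outer limit exists by monotonicity for $f\ge0$, and any exhaustion of $G$ by finite sets gives the same value. By (3.2), $m_{\alpha_g(x)}=g\cdot m_x$.

Let $V\in\mathcal U(N(F_0))$ with $F_0$ finite. By (3.2), we may replace $\mu_F$ by $\mu_{F\cup F_0}$ in the definition of $m_x$. When $F_0\subset G_k$, the coefficients of the operator
$$\sum_{F\not\subset G_k}\mu_{F\cup F_0}(f)\,p_F$$
depend only on $F\setminus F_0$. So this operator commutes with left and right multiplication by $N(F_0)$, and $m_{VxV^*}=m_x$. Such unitaries are $\|\cdot\|_2$-dense in $\mathcal U(N)$, so the equality holds for every $V\in\mathcal U(N)$.

It follows that $m_x$ is $G$-invariant whenever all $x_n$ lie in $P$. Nonamenability gives $m_x=0$. If (3.1) failed, we could choose $x_n\in\mathcal U(P)$ with $\|x_n-E_{N(G_n)}(x_n)\|_2\ge\varepsilon>0$, and then $m_x(1)\ge\varepsilon^2$. This proves (3.1).

**Step 2.** Choose a finite set $F$ such that $\|x-E_{N(F)}(x)\|_2\le1/4$ on $\mathcal U(P)$. Choose $g$ with $gF\cap F=\emptyset$. Since $V_g^*xV_g=\alpha_g(x)$, we get
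$$\|E_{N(gF)}(V_g^*E_{N(F)}(x)V_g)\|_2\ge\tfrac12\qquad(x\in\mathcal U(P)).\tag{3.3}$$

Suppose that $P\not\prec_ND$. Take $x_n\in\mathcal U(P)$ witnessing this, and put $y_n=E_{N(F)}(x_n)$. For $a_0,b_0\in B^{G\setminus F}$ and $a_1,b_1\in N(F)$,
$$E_{N(G\setminus F)}(a_0a_1y_nb_1b_0)=a_0\,E_D(a_1x_nb_1)\,b_0\longrightarrow0$$
in $\|\cdot\|_2$. By density, $\|E_{N(G\setminus F)}(ay_nb)\|_2\to0$ for all $a,b\in N$. As $gF\subset G\setminus F$, this contradicts (3.3). ∎

The second lemma provides the vacuum for Fock shifts.

**Lemma 3.2.** *Let $(\pi,U)$ be a covariant representation of $(A\otimes\mathcal T_Y,\mathrm{id}\otimes\gamma)$ with $\pi$ irreducible. Then $(\pi,U)\cong(\pi_\varrho,\chi U^\varrho)$ for an irreducible representation $\varrho$ of $A\otimes C(Y)$ and a character $\chi$ of $G$.*

*Proof.* Let $\mathcal L$ be the representation space, and suppress $\pi$ from the notation. The formula
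$$W_n(\xi_1\otimes\cdots\otimes\xi_n\otimes\zeta)=s(\xi_1)\cdots s(\xi_n)\zeta$$
defines isometries $W_n:\mathcal H^{\otimes n}\otimes\mathcal L\to\mathcal L$.

Suppose that $W_1$ is onto, so that all $W_n$ are unitary. For $f\in\ell^\infty(G)$ and $n\ge1$, put
$$f_n=W_n\big(1^{\otimes(n-1)}\otimes(f\otimes1_{\mathcal H_0})\otimes1_{\mathcal L}\big)W_n^* .$$
These operators commute with $A\otimes C(Y)$ and satisfy
$$f_{n+1}s(\xi)=s(\xi)f_n,\qquad U_gf_nU_g^*=(g\cdot f)_n .$$
Let $m(f)$ be the weak limit of $(f_n)$ along a Banach limit. The map $m$ is unital and positive, and its range commutes with all generators and their adjoints. So $m(f)$ is scalar. It follows that $m$ is an invariant mean on $G$, which is impossible.

Hence $\mathcal W=\ker W_1^*$ is nonzero. It is invariant under $A\otimes C(Y)$. Call the resulting representation $\varrho$.

The subspaces $W_n(\mathcal H^{\otimes n}\otimes\mathcal W)$, $n\ge0$, are orthogonal, and the $W_n$ embed $\pi_\varrho$ into $\pi$. By irreducibility, $\pi\cong\pi_\varrho$. Finally, $U_g(U_g^\varrho)^*$ commutes with $\pi$, so it is a scalar, and this scalar is multiplicative in $g$. ∎

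## 4. Non-conjugacy results for tensor shifts and Fock shifts

**Theorem 4.1.** *For $i=0,1$, let $\alpha^i:G\curvearrowright N_i$ be built from $(Q_i,\Lambda_i)$ as in Section 2.4. If $\alpha^0$ and $\alpha^1$ are cocycle conjugate, then $\Lambda_0\cong\Lambda_1$.*

*Proof.* Use the cocycle conjugacy to identify $N_0=N_1=N$.

**Step 1. We may assume that $D_0=D_1$ and $\alpha^0=\alpha^1$.**

By Lemma 3.1, $D_0\prec_ND_1$. Choose $\theta:D_0\to pM_k(D_1)p$ and $v$ as in Section 2.2, such that $E_{D_1}(v^*v)$ has support $p$. Expectations are applied entrywise. Irreducibility of $D_0$ gives $vv^*=1$.

We have $D_0\not\prec_NQ_1$, because $Q_1'\cap N$ is diffuse while $D_0'\cap N=\mathbb C$. Take $x_n\in\mathcal U(D_0)$ witnessing this. The identity
$$\theta(x_n)E_{D_1}(v^*v)=E_{D_1}(v^*x_nv)$$
and the support condition show that the entries of $\theta(x_n)$ satisfy the hypothesis of Lemma 2.4(2).

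The element $z=v^*v-E_{D_1}(v^*v)$ commutes with $\theta(D_0)$. Hence
$$\|E_{D_1}(z^*z)\|_2=\|E_{D_1}(z^*\theta(x_n)z)\|_2\longrightarrow0 .$$
So $v^*v\in M_k(D_1)$. Since $D_1$ is a factor, there is $w\in M_{1,k}(D_1)$ with $w^*w=v^*v$ and $ww^*=1$. The unitary $u=wv^*$ satisfies $uD_0u^*\subset D_1$.

By symmetry, there is a unitary $u'$ with $u'D_1u'^*\subset D_0$. Put $y=uu'$ and $y_0=y-E_{D_1}(y)$. Since $yD_1y^*\subset D_1$, we have, for $\lambda\in\Lambda_1$,
$$E_{D_1}(y_0u_\lambda y_0^*)=(yu_\lambda y^*)\,E_{D_1}(y_0y_0^*).$$
Letting $\lambda\to\infty$ and applying Lemma 2.4(2), we get $y_0=0$. Therefore $D_1=yD_1y^*\subset uD_0u^*\subset D_1$.

After conjugating by $u$, we have $D_0=D_1=:D$. Both actions fix $D$ pointwise, so the cocycle lies in $D'\cap N=\mathbb C$. Thus $\alpha^0=\alpha^1=:\alpha$.

**Step 2. We have $C_0\prec_NC_1$ and $C_1\prec_NC_0$.**

Take a unitary $b\in B_0^G$ of trace zero. Then $E_D(b)=0$, and $\|[x,\alpha_g(b)]\|_2\to0$ as $g\to\infty$ for every $x\in C_0$.

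Now work in the decomposition $N=C_1\rtimes\Lambda_1$. Choose finite sets $S\subset G$ and $L\subset\Lambda_1$ and an element
$$b'=\sum_{\mu\in L}b_\mu u_\mu,\qquad b_\mu\in Q_1\mathbin{\overline\otimes}(R^{S\times L}\ominus\mathbb C),\qquad\|b-b'\|_2\le\tfrac14 .$$
For $x=\sum_\lambda x_\lambda u_\lambda\in N$, write $x_K=\sum_{\lambda\in K}x_\lambda u_\lambda$, where $K=LL^{-1}$. We claim that
$$\limsup_{g\to\infty}|\langle x\alpha_g(b'),\alpha_g(b')x\rangle|\le\|b'\|^2\,\|x_K\|_2\,\|x\|_2 .\tag{4.1}$$

By density, we may assume that $x\in N_1(F)$ for a finite set $F$, and that $gS\cap F=\emptyset$. In the coordinates $gS\times\Lambda_1$, the Fourier coefficients of $x_\lambda u_\lambda\alpha_g(b')$ lie in $R^{gS\times\lambda L}\ominus\mathbb C$. Those of $\alpha_g(b')x$ lie in $R^{gS\times L}\ominus\mathbb C$. These spaces are orthogonal unless $\lambda\in K$, which proves (4.1).

For $x\in\mathcal U(C_0)$, both vectors in (4.1) have norm at least $3/4$, and their distance is at most $1/2+o(1)$. So the left side of (4.1) is at least $7/16$. Thus $\|x_K\|_2$ is bounded below on $\mathcal U(C_0)$, and $C_0\prec_NC_1$. The other relation follows by symmetry.

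**Step 3. The groups are isomorphic.**

We use an argument of the type of [IPP08, Lemma 8.4]. Write $u_\lambda$ and $v_\mu$ for the canonical unitaries of $\Lambda_0$ and $\Lambda_1$.

Let $\mathcal E\subset L^2(N)$ be a nonzero $C_0$-$C_1$-subbimodule. Its translates $u_\lambda\mathcal E$ span an $N$-$C_1$-subbimodule, which is all of $L^2(N)$ because $C_1'\cap N=\mathbb C$. Likewise, the translates $\mathcal Ev_\mu$ span $L^2(N)$.

By Step 2, there are therefore two nonorthogonal subbimodules, one of finite right dimension and one of finite left dimension. Polar decomposition of the product of their projections gives a nonzero subbimodule with both dimensions finite. It contains an irreducible subbimodule $\mathcal E$ of finite index.

If $u_\lambda\mathcal E\cong\mathcal E$, Frobenius reciprocity embeds $L^2(C_0)u_\lambda$ into $\mathcal E\otimes_{C_1}\overline{\mathcal E}$. The bimodules $L^2(C_0)u_\lambda$ are irreducible and pairwise inequivalent. So these $\lambda$ form a finite subgroup, which is trivial because $\Lambda_0$ is torsion-free.

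Thus $L^2(N)=\bigoplus_\lambda u_\lambda\mathcal E$ is a decomposition into pairwise inequivalent irreducible bimodules. The same holds for $L^2(N)=\bigoplus_\mu\mathcal Ev_\mu$. The formula $u_\lambda\mathcal E=\mathcal Ev_{\delta(\lambda)}$ then defines an isomorphism $\delta:\Lambda_0\to\Lambda_1$. ∎

**Theorem 4.2.** *Let $A$ be a unital separable simple C\*-algebra. For $i=0,1$, let $\gamma^i:G\curvearrowright\mathcal T_{Y_i}$ be as in Section 2.5. If $\mathrm{id}_A\otimes\gamma^0$ and $\mathrm{id}_A\otimes\gamma^1$ are cocycle conjugate, then $Y_0$ and $Y_1$ are homeomorphic.*

*Proof.* For an action on a unital algebra $\mathcal B$, let $X$ be the set of classes of covariant representations $(\pi,U)$ with $\pi$ irreducible. Give $X$ the topology inherited from the spectrum of the full crossed product $\mathcal B\rtimes G$. Characters of $G$ act on $X$ by $(\pi,U)\mapsto(\pi,\chi U)$. Let $\mathcal I$ be the algebra of bounded continuous functions on $X$ that are invariant under all characters.

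A cocycle conjugacy induces an isomorphism of full crossed products that preserves the coefficient algebras and intertwines the dual actions. So $\mathcal I$ is a cocycle conjugacy invariant. It remains to show that $\mathcal I\cong C(Y)$ for the action $\mathrm{id}_A\otimes\gamma$.

By Lemma 3.2, every point of $X$ has the form $(\pi_\varrho,\chi U^\varrho)$. Here $\varrho=\varrho_0\otimes\operatorname{ev}_y$, with $\varrho_0$ an irreducible representation of $A$. Assigning $y$ to this point defines a character-invariant surjection $q:X\to Y$.

We claim that $q$ is continuous. Let $(\pi_j,\chi_jU_j)\to(\pi,\chi U)$ be a convergent net, written in this Fock form, with images $y_j$ and $y$. Take a unit vacuum vector $\xi$ for $\pi$. After passing to a subnet, its vector state on the crossed product is the weak\* limit of states given by unit vectors $\xi_j$ in the representations $(\pi_j,\chi_jU_j)$ [Di77, 3.4.11]. In particular,
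$$\|\overline{\chi(g)}\chi_j(g)U_j(g)\xi_j-\xi_j\|\longrightarrow0\qquad(g\in G).$$

On the complement of the vacuum space, $\bar\chi\chi_jU_j$ is a multiple of the regular representation, by Fell absorption. Since $G$ is nonamenable, these multiples have a common spectral gap. So the component of $\xi_j$ in that complement tends to zero. For $c\in C(Y)$, it follows that
$$\lim_jc(y_j)=\lim_j\langle\pi_j(c)\xi_j,\xi_j\rangle=c(y).$$
This proves the claim. Hence $c\mapsto c\circ q$ embeds $C(Y)$ into $\mathcal I$.

Conversely, the map $\varrho\mapsto(\pi_\varrho,U^\varrho)$ is induction through the Fock module. It is therefore continuous on the spectrum $\widehat A\times Y$ of $A\otimes C(Y)$. Since $A$ is simple, $\widehat A$ has the indiscrete topology. So for $f\in\mathcal I$, the value $f(\pi_\varrho,\chi U^\varrho)$ depends only on $y$, and does so continuously. Thus $\mathcal I\cong C(Y)$. ∎

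## 5. Proofs of Theorems A–C

**Proof of Theorem B.** Given $H$, take $\Lambda=\Lambda_H$ from Lemma 2.3 and consider $\mathrm{id}_A\otimes\beta^\Lambda$. By Lemma 2.5,
$$A\otimes E_\Lambda\cong A\otimes\mathcal Z\otimes E_\Lambda\cong A .$$

Since $E_\Lambda$ has a unique trace $\tau_E$, every tracial state on $A\otimes E_\Lambda$ has the form $\tau\otimes\tau_E$. By Lemma 2.4(1), $\beta^\Lambda$ is outer on the factor $\pi_{\tau_E}(E_\Lambda)''$. A unitary implementing $\mathrm{id}\otimes\beta_g^\Lambda$ on a weak closure would give, by slicing, a nonzero intertwiner in this factor. So $\mathrm{id}_A\otimes\beta^\Lambda$ is strongly outer.

Isomorphic groups $H$ give conjugate actions. Conversely, suppose that the actions associated with $H_0$ and $H_1$ are cocycle conjugate. The isomorphism carries an extremal trace to an extremal trace, and it extends to the weak closures. For an extremal trace $\tau\otimes\tau_E$, the extended action is the one in Section 2.4, with
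$$Q=\pi_\tau(A)''\mathbin{\overline\otimes}R^{\{*\}\times\Lambda}.$$
Theorem 4.1 gives $\Lambda_{H_0}\cong\Lambda_{H_1}$. Taking centers, $H_0\cong H_1$.

Finally, enumerate $\Lambda_H$ in a Borel way. Generate $A\otimes E_\Lambda$ by fixed generators of $A$, fixed generators of each copy of $\mathcal Z$, and the $u_\lambda$. The group $G$ permutes these generators. They act faithfully on a fixed Hilbert space, with matrix coefficients that are Borel in $H$. So Lemma 2.1 transports the actions to $A$ in a Borel way. ∎

**Proof of Theorem C.** The upper bound is Lemma 2.2. For the lower bound, by [Zi16] it suffices to reduce homeomorphism of nonempty compact sets $K\subset[0,1]^{\mathbb N}$.

Choose, in a Borel way, a dense sequence $(k_n)$ in $K$ in which every term is repeated infinitely often. As in [Zi16], attach isolated points by putting
$$K^+=(K\times\{0\})\cup\{(k_n,1/n):n\ge1\}.$$
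Let $Y_K=(K^+\times[0,1])/(K^+\times\{0\})$ be the cone over $K^+$. The segments over the isolated points have dense union. Restriction to them gives a faithful representation $\rho$ of $C(Y_K)$ on $\ell^2(\mathbb N)\otimes L^2[0,1]$.

Since $Y_K$ is contractible, $A\otimes\mathcal T_{Y_K}\cong A\otimes\mathcal O_\infty\cong A$. By Lemma 2.6, the action $\mathrm{id}_A\otimes\gamma$ is outer.

Let $f:K\to K'$ be a homeomorphism. A back-and-forth construction gives a permutation $\varsigma$ of $\mathbb N$ with $d(f(k_n),k'_{\varsigma(n)})\to0$. Together, $f$ and $\varsigma$ define a homeomorphism $K^+\to K'^+$. The induced homeomorphism of cones intertwines the two representations through the permutation unitary of $\varsigma$. So the actions are conjugate.

Conversely, if the actions are cocycle conjugate, Theorem 4.2 gives $Y_K\cong Y_{K'}$. To recover $K$, consider the points of $Y_K$ that correspond to $0$ under a homeomorphism of an open neighborhood onto $[0,1)$.

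- The vertex is not such a point, since it disconnects each of its neighborhoods.
- No other point over a nonisolated point of $K^+$ is such a point, since $Y_K$ is not locally connected there.
- On the remaining segments, only the free endpoints qualify.

The accumulation points of these free endpoints form a copy of $K$. Hence $K\cong K'$.

For Borel dependence, generate $A\otimes\mathcal T_{Y_K}$ by fixed generators of $A$, the coordinate functions of the embedding $(z,t)\mapsto(tz,t)$ of the cone, and the $s(\delta_g\otimes e_n)$ for a fixed orthonormal basis $(e_n)$. The group $G$ permutes these generators. Take the Fock representation induced from the tensor product of $\rho$ with a fixed representation of $A$. It is faithful by simplicity, and its matrix coefficients are Borel in $K$. Apply Lemma 2.1. ∎

**Proof of Theorem A.** The algebra $A$ either has a tracial state or is purely infinite [GJS00]. In the first case, combine Theorem B with [PS24]. In the second case, $A$ is a Kirchberg algebra and outer actions are strongly outer. Theorem C then applies, because graph isomorphism is an orbit equivalence relation of a Polish group.

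There is a continuum of isomorphism classes of countable graphs, and their isomorphism relation is complete analytic. This gives the remaining assertions. Strongly self-absorbing C\*-algebras are unital, separable, simple, nuclear and $\mathcal Z$-stable [TW07, Wi11], so they are covered. ∎
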